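\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,latexsym}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\epf}{\hfill$\Box$\medskip}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\begin{document}

\title{Minimal surfaces of finite total curvature as limits of\\
constant mean curvature surfaces with Delaunay ends}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction and statement of the results}

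We prove that every complete oriented minimal surface of finite total curvature
in $\RR^3$ is a blow-up limit of complete surfaces of constant mean curvature
one (CMC) with finitely many embedded Delaunay ends. This removes the hypotheses
on the Jacobi operator and on the ends from the gluing theorem of Mazzeo and
Pacard \cite{MP}, at the price of a controlled number of additional ends. We
also determine the least genus which the CMC surfaces can have.

Korevaar, Kusner and Solomon \cite{KKS} showed that a properly embedded annular
CMC end is asymptotic to an embedded Delaunay surface. We write $\cM_{g,n}$ for
the set of complete, connected, immersed CMC surfaces of genus $g$ with $n$
ends, all of this kind. Examples with $n\geq3$ were first constructed by
Kapouleas \cite{Ka}. An element of $\cM_{g,n}$ is {\it nondegenerate} if it has
no nonzero decaying Jacobi field, and it is then a smooth point of the moduli
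space \cite{KMP}.

Throughout, $\Sigma_0$ is a complete, connected, oriented, nonflat, immersed
minimal surface of genus $g$, with $k$ ends and total curvature $-4\pi d$. Each
end winds around its limiting normal direction a certain number of times,
called its {\it multiplicity}. By the Jorge--Meeks formula the number of ends
of even multiplicity is even, and we call it $2e$.

If all multiplicities equal one, $\Sigma_0$ is a {\it $k$-noid}, and each end
is planar or catenoidal. We call an end {\it positive} if it is catenoidal and
the unit normal $N$ tilts toward its axis. The {\it nullity} $\nu$ of a
$k$-noid is the dimension of the space of Jacobi fields which are $O(|x|^{-2})$
at infinity. The $k$-noid is {\it nondegenerate} when $\nu=0$.

For immersions $X_\e$ and $X$, we write $X_\e\to X$ if for every $R$ there are
a compact domain $K\supset X^{-1}(\bar B_R)$ and, for small $\e$, embeddings
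$\iota_\e$ of $K$ into the domain of $X_\e$, such that
\[
X_\e\circ\iota_\e\to X\ \mbox{ in }{\cal C}^\infty(K),\qquad
|X_\e|>R\ \mbox{ outside }\iota_\e(K).
\]
Thus the entire part of the surface in any fixed ball converges, with no extra
sheets. By a diagonal argument, a limit of limits is again a limit.

\medskip
\noindent{\bf Theorem A} (Mazzeo--Pacard \cite[\S1]{MP}). {\it Let $\Sigma_0$
be a nondegenerate $k$-noid all of whose ends are positive. For small $\e>0$
there are nondegenerate $\Sigma_\e\in\cM_{g,k}$ with
$\e^{-1}\Sigma_\e\to\Sigma_0$. They are Alexandrov embedded if $\Sigma_0$ is.}
\medskip

The 1998 statement asks only that the ends be catenoidal. Positivity is
implicit, since each end is matched with an embedded Delaunay surface oriented
by its inward normal, and we use only this case. In genus zero, Traizet
\cite{T2} gave a proof by loop groups which also allows nodoidal ends, and
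Raujouan \cite{Ra} carried that proof over to hyperbolic space. Both require
nondegeneracy and catenoidal ends. The r\^ole of nondegeneracy in CMC gluing is
surveyed in \cite{Ma}.

Our main result makes no assumption on $\Sigma_0$ beyond the standing ones.

\begin{theorem}\label{th:1}
For every $\Sigma_0$ there are an integer $n\leq10^4d$ and, for all small
$\e>0$, nondegenerate surfaces $\Sigma_\e\in\cM_{g+e,\,n}$ such that
$\e^{-1}\Sigma_\e\to\Sigma_0$. If $e=0$, one can take $n\leq40d$.

The genus is optimal: $\Sigma_0$ is not a limit of dilated elements of
$\bigcup_{g'<g+e}\bigcup_{n'}\cM_{g',n'}$.
\end{theorem}

For $k$-noids we have a finer statement, which reduces to Theorem A when
$k'=\nu=0$.

\begin{theorem}\label{th:2}
Let $\Sigma_0$ be a $k$-noid of nullity $\nu$, and let $k'$ be the number of
its ends which are not positive. If $\nu>0$, suppose that at least one end is
catenoidal. Then Theorem \ref{th:1} holds with
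\[
n\leq k+k'+2\nu .
\]
If $k'=0$ and $\Sigma_0$ is Alexandrov embedded, then the $\Sigma_\e$ can be
taken Alexandrov embedded, whatever the value of $\nu$.
\end{theorem}

The Costa--Hoffman--Meeks surfaces are degenerate, and each has a planar end
and a catenoidal end which is not positive. Nevertheless:

\begin{corollary}\label{co:1}
For each $g\geq1$, the Costa--Hoffman--Meeks surface of genus $g$ is a limit of
dilated nondegenerate elements of $\cM_{g,n}$, for some $n\leq7$.
\end{corollary}

\begin{corollary}\label{co:2}
Every compact piece of a connected oriented minimal surface in $\RR^3$ is a
smooth limit of domains in dilated nondegenerate elements of
$\bigcup_{g,n}\cM_{g,n}$.
\end{corollary}

Additional ends cannot be avoided in general: Enneper's surface has one end,
while the balancing formula shows that $\cM_{g,1}$ is empty. We do not claim
that our bounds on $n$ are sharp, or that $\Sigma_\e$ is continuous in $\e$. In
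particular we do not decide whether a degenerate $k$-noid with positive ends is
always a limit of CMC surfaces with exactly $k$ ends.

We use Theorem A as it stands. What we prove is a density theorem:
{\it every $\Sigma_0$ is a limit of nondegenerate $n$-noids with positive
ends}, with the genus and the bounds stated above. Its proof is finite
dimensional, and several of its ingredients come from elsewhere. We use the
spinor representation as developed by Kusner and Schmitt \cite{KS}. Controlling
periods by allowing poles of high order is familiar from the work of L\'opez,
Alarc\'on and Forstneri\v c \cite{Lo,AF,AL}, whose approximating surfaces have
ends of uncontrolled multiplicity. We join surfaces by opening nodes, following
Traizet \cite{T1}. The count of Jacobi fields in \S6 goes back to P\'erez and
Ros \cite{PR} and to \cite{KMP}. Small ends were attached to nondegenerate CMC
surfaces in \cite{MPP}; we attach them to degenerate minimal surfaces in order
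to cancel the cokernel.

After fixing notation in \S2, we show in \S3 that raising the multiplicities of
the ends removes all obstructions to deformation. In \S4 we build two kinds of
caps, from branched covers of the catenoid and of Enneper's surface, and in \S5
we attach them. Degenerate $k$-noids are treated more economically in \S6.
Nondegeneracy and the existence statements are proved in \S7, and the lower
bound for the genus in \S8.

\section{Notation and definitions}

\subsection{Spinors}

For $v,w\in\CC^2$ put $v\wedge w=v_1w_2-v_2w_1$, $jv=(-\bar v_2,\bar v_1)$, and
\[
\theta(v,w)=\big(v_1w_1-v_2w_2,\ i(v_1w_1+v_2w_2),\ v_1w_2+v_2w_1\big),
\qquad\theta(v)=\theta(v,v).
\]
For $v\neq0$ define $N(v)$ by $\theta(v,jv)=-|v|^2N(v)$. This is the unit
vector with stereographic projection $v_2/v_1$, and $N(jv)=-N(v)$. We extend
the Euclidean product bilinearly to $\CC^3$. The group $SU(2)$ commutes with
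$j$ and induces all rotations of $\RR^3$, so the following facts may be checked
at $v=(1,0)$.
\begin{itemize}
\item[(a)] $\langle\theta(v),\theta(w,w')\rangle=-2(v\wedge w)(v\wedge w')$,
and $\theta(v,\cdot)$ is an isomorphism of $\CC^2$ onto $\theta(v)^\perp$.
\item[(b)] The maps $\re\theta(v,\cdot)$ and $\im\theta(v,\cdot)$ are onto
$\RR^3$. The second has kernel $\RR\,jv$.
\item[(c)] For $c\in\CC$, the vector $\re(c\,\theta(v))$ is orthogonal to
$N(v)$ and has length $|c||v|^2$. Also $|\theta(v,w)|\leq\sqrt2\,|v||w|$.
\end{itemize}
Suppose that $dX=\pm\re(\theta(F)z^l\,dz)$, and that $|F-f|\leq|f|/10$ on a
radial segment $[z_0,z_1]$ for some constant $f\in\CC^2$. Then (c) gives
\begin{equation}\label{eq:radial}
|X(z_1)-X(z_0)|\geq\frac12|f|^2\,\Big|\int_{|z_0|}^{|z_1|}r^l\,dr\Big|.
\end{equation}

\subsection{Blocks}

We shall need minimal surfaces with some prescribed branch points. Let $C$ be a
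compact connected Riemann surface with disjoint finite subsets
$P\neq\emptyset$ (the {\it ends}) and $T$ (the {\it tips}). Give each of these
points a multiplicity $m\geq1$. Let $L$ be a line bundle with an isomorphism
\[
L^2\cong K_C(D),\qquad D=\sum_{p\in P}(m_p+1)p-\sum_{t\in T}(m_t-1)t .
\]
For a pair of sections $s\in H^0(L)^2$, we may regard $\theta(s)$ as a triple
of meromorphic one-forms. Its real periods define
\[
\Pi(s)=[\re\theta(s)]\in H^1(C\setminus P,T;\RR^3).
\]

\begin{definition}
These data form a block if $s_1$ and $s_2$ have no common zero, $s_2/s_1$ is
not constant, and $\Pi(s)=0$. Its degree is $\deg L$. The block is regular if
$H^1(L(-T))=0$ and the restriction of $d\Pi_s$ to $H^0(L(-T))^2$ is onto.
\end{definition}

A block defines a conformal minimal map $X=\re\int\theta(s)$ on $C\setminus P$,
which we normalize to vanish on $T$. It is an immersion away from $T$, and its
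Gauss map $N(s)$ extends to $C$. By Osserman's theorem \cite{O}, blocks without
tips correspond exactly to the surfaces $\Sigma_0$ of the introduction; $L$ is
the pull-back of ${\cal O}(1)$ by the Gauss map. Comparing degrees gives the
Jorge--Meeks formula
\begin{equation}\label{eq:JM}
2d=2g-2+k+\sum m_p .
\end{equation}

At an end of multiplicity one, write $s=(v/z+w+O(z))\sqrt{dz}$. The period
around the end vanishes exactly when $\im\theta(v,w)=0$, that is, when
$w=\alpha\,jv$ with $\alpha$ real. In that case
\begin{equation}\label{eq:end}
X=-\re(\theta(v)/z)-2\alpha|v|^2N(v)\log|z|+O(1).
\end{equation}
So the end is catenoidal if $\alpha\neq0$, and positive if $\alpha>0$.

Given a surface with positive or Delaunay ends, cut off each end by a distant
plane orthogonal to its axis and insert a planar disc. We say that the surface
is {\it Alexandrov embedded} if the resulting closed surface bounds an immersed
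handlebody into which $N$ points.

\subsection{Varying the conformal structure}

A {\it slice} at a block without tips consists of
\begin{itemize}
\item a point $o\notin P$ and an integer $\ell\geq0$ with $H^1(L(\ell o))=0$;
\item closed curves, avoiding $o$, which form a basis of
$H_1(C\setminus P;\RR)$;
\item a holomorphic family of complex structures $C_\tau$, for $\tau$ near $0$
in some $\CC^h$, with $C_0=C$, all equal outside a closed disc $\Omega$
disjoint from $P\cup\{o\}$.
\end{itemize}
The square root $L$ deforms uniquely to $L_\tau$, which is identified with $L$
outside $\Omega$.

We use Grauert's theorem \cite[\S I.8]{BHPV} in the following form. Given a
line bundle on a proper flat family of curves over a smooth base, if $H^1$
vanishes on one fibre, then it vanishes on nearby fibres, and the spaces $H^0$
form a holomorphic vector bundle whose local sections are sections over the
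total space. Hence the pairs $(\tau,s')$ with $s'\in H^0(L_\tau(\ell o))^2$
form a manifold. On it we define
\[
\Phi(\tau,s')=\big(\mbox{periods of $\re\theta(s')$ on the chosen curves, \
polar part of $s'$ at $o$}\big),
\]
with values in $\RR^{3(2g+k-1)}\times\CC^{2\ell}$. The zeros of $\Phi$ near
$(0,s)$ are blocks.

\begin{definition}
A block without tips is unobstructed if $d\Phi_{(0,s)}$ is onto for some slice.
\end{definition}

A regular block without tips is unobstructed: take $\ell=h=0$.

\section{Raising the multiplicities of the ends}

In this section we fix a block of genus $g$ and degree $d$ with $k$ ends, and
put $\mu=\sum_{t\in T}(m_t+1)$.

\begin{lemma}\label{le:RR}
There is an effective divisor $E_0$ supported in $P$, with
$\deg E_0\leq4d+6g+2\mu-4$, such that $H^1(L(E_0-T))=0$ and
$\psi\mapsto[\theta(s,\psi)]$ maps $H^0(L(E_0-T))^2$ onto
$H^1(C\setminus P,T;\CC^3)$.
\end{lemma}

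\pf The Wronskian $W=s\wedge ds$ is a nonzero section of $L^2\otimes K_C$. Its
divisor has degree $2d+2g-2$. Split it as $\cR_P+\cR'$, with $\cR_P$ supported
in $P$ and $\cR'$ away from $P$. Fix $p_0\in P$ and set
\[
Z=\cR'+\sum_T(m_t+1)t,\qquad r=2\deg Z+2g,\qquad E_0=\cR_P+rp_0 .
\]
The bound on $\deg E_0$ is immediate, and $\deg L(E_0-T)>2g-2$.

The space $H^0(K_C(P+rp_0))$ has dimension $g-1+k+r$, and its exact forms have
dimension $r-g$. It therefore maps onto $H^1(C\setminus P;\CC)$, which has
dimension $2g+k-1$. Since $\deg(rp_0-2Z)=2g$, the jets along $2Z$ of a function
in $H^0({\cal O}(rp_0))$ can be prescribed freely. Adding the differential of
such a function adjusts both the integrals between tips and the jet of a form
along $Z$. Thus any class in $H^1(C\setminus P,T;\CC^3)$ is represented by a
triple $\eta$ of forms with divisors at least $Z-P-rp_0$.

It remains to make $\eta$ orthogonal to $\theta(s)$. Regard $\theta(s)$ as a
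triple of sections of $L^2$. Then $f=\langle\theta(s),\eta\rangle/W$ is a
section of ${\cal O}(G)$, where $G=E_0+P-\sum_T(m_t+1)t$. We have
$\deg G>2d+2g-2$, so $H^1(L^{-2}(G))=0$. The exact sequence
\[
0\to L^{-2}(G)\stackrel{s}{\longrightarrow}L^{-1}(G)\oplus L^{-1}(G)
\stackrel{s\wedge}{\longrightarrow}{\cal O}(G)\to0
\]
now gives $\chi\in H^0(L^{-1}(G))^2$ with $s\wedge\chi=f$. Put
$F=\theta(s,\chi)\in H^0({\cal O}(G))^3$. By (a),
$\langle\theta(s),dF\rangle=-2Wf$, so $\eta+\frac12dF$ is orthogonal to
$\theta(s)$.

This form has the same class as $\eta$, because $F$ vanishes on $T$. It
vanishes to order at least $m_t$ at $t$, and its pole at $p$ has order at most
$E_0(p)+2\leq E_0(p)+m_p+1$. It is therefore a triple of sections of
$L^2(E_0-T)$. By (a) it equals $\theta(s,\psi)$ for some
$\psi\in H^0(L(E_0-T))^2$. \epf

We next deform the block so that it really has poles of higher order. We must
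make sure that the new sheets stay away from the origin.

\begin{proposition}\label{pr:raise}
Let $E\geq E_0+P$ be a divisor supported in $P$. For a dense set of choices of
unit vectors $(N_p)_{p\in P}$, there are regular blocks $X_\delta$ on $C$, for
small $\delta>0$, with line bundle $L(E)$ and the following properties.
\begin{enumerate}
\item The end $p$ has multiplicity $m_p+2E(p)$ and normal $N_p$. The tips keep
their multiplicities and normals.
\item If $T=\emptyset$, then $X_\delta\to X$.
\item If $T\neq\emptyset$ and $X^{-1}(0)=T$, then $X_\delta^{-1}(0)=T$.
\end{enumerate}
\end{proposition}

\pf At an end $p$ write $m=m_p$, $r=E(p)\geq1$ and $M=m+2r$. Use a frame of
$L(E)$ whose square is $z^{-M-1}dz$. In this frame $s=z^r(f+O(z))$ with
$f\neq0$. For $v\in\CC^2\setminus\CC f$ and $\zeta\in\CC^*$ consider
\[
Y_v(\zeta)=-\re\Big(\frac{\theta(f)}{m\,\zeta^{m}}
+\frac{2\theta(f,v)}{(m+r)\,\zeta^{m+r}}+\frac{\theta(v)}{M\zeta^{M}}\Big).
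\]
Its differential in $v$ is $\re\theta(v',\cdot)$, where $v'$ is a nontrivial
combination of $f$ and $v$. This is onto by (b). Since $\dim_\RR\CC^*<3$,
parametric transversality shows that $Y_v$ has no zero for almost every $v$.
Fix such a $v=v_p$ at each end, and let $N_p=N(v_p)$. Applying (c) near $0$ and
$\infty$ gives
\begin{equation}\label{eq:Y}
|Y_v(\zeta)|\geq c\,(|\zeta|^{-m}+|\zeta|^{-M}),\qquad c>0 .
\end{equation}

Because $H^1(L(E-P-T))=0$, some $\psi\in H^0(L(E-T))^2$ takes the value $v_p$
at each $p$. By Lemma \ref{le:RR} and the implicit function theorem, there is
$\chi_\delta=O(\delta)$ in $H^0(L(E_0-T))^2$ such that
$s_\delta=s+\delta\psi+\chi_\delta$ satisfies $\Pi(s_\delta)=0$. Moreover
$d\Pi_{s_\delta}$ is still onto when restricted to $H^0(L(E_0-T))^2$. Near $p$,
\[
s_\delta=z^rf+\delta v+O\big(|z|(|z|^r+\delta)\big).
\]
As $f$ and $v$ are independent, $s_\delta$ has no zero in a fixed neighbourhood
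of $p$, and for small $\delta$ it has none elsewhere. So it defines a regular
block with property 1.

Clearly $X_\delta$ converges smoothly to $X$ on compact subsets of
$C\setminus P$. Near $p$ put $\omega=|z|^{-m}+\delta^2|z|^{-M}$. The
differential of $X_\delta(z)-\delta^{-m/r}Y_v(\delta^{-1/r}z)$ is $O(\omega)$,
uniformly in $\delta$. Integrating radially from $|z|=r_0$, we find that this
difference is at most $c'r_0\,\omega+c''(r_0)$. For $r_0$ small, (\ref{eq:Y})
then yields
\[
|X_\delta(z)|\geq\frac c2|z|^{-m}-c''(r_0),\qquad 0<|z|\leq r_0 .
\]
This proves 2. It also proves 3, since by (\ref{eq:radial}) $X_\delta$ has no
zero in a fixed punctured neighbourhood of each tip. \epf

\section{Caps}

\begin{definition}
A cap is a regular block of genus zero with $T\neq\emptyset$ and
$X^{-1}(0)=T$.
\end{definition}

\subsection{Caps with one tip}

\begin{proposition}\label{pr:cap1}
For each odd $m$ there is a cap with $2m$ ends, all positive, and a single tip
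of multiplicity $m$. The normal at the tip can be prescribed.
\end{proposition}

\pf The last assertion follows by rotation. Write $m=2a+1$, $n=2m$ and $b=a+m$,
so that $a+b=n-1$. On the Riemann sphere with coordinate $u$ consider
\[
\sigma=\frac{(u^a,u^b)}{u^n-1}\sqrt{du}.
\]
When $m=1$, expansion at $u=\pm1$ gives $w=\frac12jv$, so this is a catenoid
with two positive ends. In general $\sigma$ describes, up to scale, the
pull-back of that catenoid by $u\mapsto u^m$. It has positive ends at the
$n$th roots of unity. We take $T=\{0\}$. Since the catenoid is embedded,
$X^{-1}(0)=T$. When $a>0$ there is an unwanted branch point at $\infty$.

\medskip
{\bf Step 1: the periods.} The space $H^0(L(-T))^2$ consists of the pairs
\begin{equation}\label{eq:var}
\dot\sigma=\frac{\big(\sum x_lu^l,\ \sum y_lu^l\big)}{u^n-1}\sqrt{du},
\qquad a<l\leq n-1,
\end{equation}
and $H^1(L(-T))=0$. The linearized real period around a root of unity $\zeta$
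is equivalent to the pair
\[
F(\zeta)=n^2\big(\Res_\zeta\sigma_1\dot\sigma_1
+\overline{\Res_\zeta\sigma_2\dot\sigma_2}\,\big),\qquad
G(\zeta)=n^2\im\Res_\zeta(\sigma_2\dot\sigma_1+\sigma_1\dot\sigma_2).
\]
We must show that every complex $F$ and real $G$ of mean zero are attained.
Put $x_l=y_l=0$ for $0\leq l\leq a$, and $y'_l=\bar y_{n-1-l}$. From
\begin{equation}\label{eq:res}
n^2\Res_\zeta\frac{u^r\,du}{(u^n-1)^2}=(r+1-n)\zeta^{r+1}
\end{equation}
we obtain
\[
F=\sum_{l=0}^{n-1}(l-b)(x_l-y'_l)\zeta^{l-b},\qquad
G=\im\sum_{l=0}^{n-1}(l-a)(x_l+y'_l)\zeta^{l-a}.
\]
Here $x_l$ is free for $l>a$ and $y'_l$ is free for $l<b$. So every difference
$x_l-y'_l$ is free, and $F$ can be prescribed. Without altering $F$, we may
then change $x_b$, and change $x_l$ and $y'_l$ by equal amounts for $a<l<b$.
This adds to $G$ an arbitrary function $\im\sum_{r=1}^mc_r\zeta^r$. Since
$n=2m$, every real function of mean zero has this form. If $a=0$ the proof is
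finished.

\medskip
{\bf Step 2: the branch point.} Suppose $a>0$. Consider the larger family of
pairs whose numerators have exponents in $[a,n-1]$ and whose $n$ poles are
allowed to move. By Step 1, the solutions of the period problem form a
submanifold near $\sigma$. Omitting $\sqrt{du}$, the tangent space to the
family at $\sigma$ consists of the rational pairs which are $O(u^a)$ at $0$ and
$O(u^{-1})$ at $\infty$, with poles only at the roots of unity, of order at
most two, and with each second order coefficient proportional to the residue of
$\sigma$ there. One such pair is
\[
\psi=u^{b+1}\sigma'+\frac{b+1}2u^b\sigma-\frac a2\,\frac{(0,u^{2b})}{u^n-1}.
\]
Indeed $b-n+\frac{b+1}2=\frac a2$, so at infinity $\psi_2=O(u^{-2})$, while
$\psi_1=-\frac{b+1}2u^{-1}+O(u^{-2})$.

The first two terms of $\psi$ change $\theta(\sigma)$ by a Lie derivative,
which has no residues. By (\ref{eq:res}), the third contributes to $F$ a
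multiple of $\zeta^{a-2b}$. Using Step 1, choose $\dot\sigma$ as in
(\ref{eq:var}) so that $\psi+\dot\sigma$ has zero linearized periods. The
coefficient of $\zeta^a$ in the function $F$ of $\dot\sigma$ is $a\,x_{n-1}$.
Since $2b=n+2a$ is not divisible by $n$, it follows that $x_{n-1}=0$. Hence
the first component of $\psi+\dot\sigma$ has a nonzero $u^{-1}$ term.

Let $\sigma_\delta$ be a curve of solutions tangent to $\psi+\dot\sigma$. In
the coordinate $z=1/u$ and the frame $\sqrt{dz}$ it is a constant multiple of
\[
\big(z^b(1+O(z))+\delta(c+O(z))+O(\delta^2),\ \ z^a(1+O(z))+O(\delta)\big),
\qquad c\neq0 .
\]
At a common zero near $z=0$ we would have $\delta=O(|z|^b)$ and
$|z|^a=O(\delta)$. As $b>a$, this is impossible for $\delta>0$. So
$\sigma_\delta$ is a block for small $\delta>0$. It is regular and its ends are
positive, these being open conditions. Finally $X^{-1}(0)=T$ persists, by
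(\ref{eq:radial}) near the tip and the ends, and by uniform convergence
elsewhere. \epf

\subsection{Caps with two tips}

\begin{proposition}\label{pr:cap2}
Let $M\geq2$, and let $N_1,N_2$ be unit vectors making an angle in
$(0,2\pi/3)$. There is a cap of degree at most $10M$ with exactly two tips, of
multiplicity $M$ and with normals $N_1,N_2$, all of whose ends have odd
multiplicity.
\end{proposition}

\pf Enneper's surface has spinor $(1,u)\sqrt{du}$. With $u=x+iy$ it is
\[
X=\big(x-x^3/3+xy^2,\ -y-x^2y+y^3/3,\ x^2-y^2\big).
\]
The set $X_2=0$ consists of the line $y=0$, on which $X_3\geq0$, and the
hyperbola $y^2=3(1+x^2)$, on which $X_3<0$ and $X_1=4x+8x^3/3$. So for $u$ on
the hyperbola, the preimage of $X(u)$ is exactly $\{u,\bar u\}$. The normals at
these two points make the angle $2\arcsin(3/(2|y|))$, which takes every value
in $(0,2\pi/3]$.

After a rigid motion, such a double point lies at the origin and has normals
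$N_1,N_2$. Take the $M$-sheeted cyclic cover of the sphere branched over $u$
and $\bar u$. This is a block of genus zero and degree $M$, with the required
tips, with $X^{-1}(0)=T$, and with $M$ ends of multiplicity three. Lemma
\ref{le:RR} gives $\deg E_0\leq8M$. Now apply Proposition \ref{pr:raise} with
$E=E_0+P$. \epf

\section{Matching the spinors}

We now attach very large caps to the ends of a block.

\begin{proposition}\label{pr:glue}
Let $A$ be an unobstructed block of genus $g$, and let $B_1,\ldots,B_r$ be
caps, with sets of tips $T_1,\ldots,T_r$. Suppose that the tips are paired
bijectively with some of the ends of $A$, and that paired points have equal
multiplicities and equal normals.

Then $A$ is a limit of unobstructed blocks of genus $g+\sum(|T_i|-1)$, whose
degree is the sum of the degrees of the pieces. Their ends correspond to the
unpaired ends of $A$ and the ends of the caps. Multiplicities are preserved,
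and positive ends remain positive.
\end{proposition}

\pf Let $B$ be the disjoint union of the caps, with spinor $\sigma$ and set of
tips $T$. Let $s$ be the spinor of $A$, and fix a slice for which $d\Phi_A$ is
onto.

\medskip
{\bf Step 1: the family of curves.} For a pair $(p,t)$ of multiplicity $m$,
choose coordinates $z$ at $p$ and $u$ at $t$, and frames $\xi_p,\xi_t$ of
$L_A,L_B$ with
\[
\xi_p^2=z^{-m-1}dz,\qquad\xi_t^2=-u^{m-1}du .
\]
The normals agree, so the values of $s$ at $p$ and of $\sigma$ at $t$ in these
frames are proportional. Multiplying $u$ by a constant, we make them equal.

Identify each $p$ with its $t$, and open the resulting nodes by
$zu=\lambda_t$. Let the complex structure of $A$ vary with $\tau$ as in the
slice. This is a proper flat family of curves with parameters $(\tau,\lambda)$.
Identifying $\xi_p$ with $\xi_t$ gives a line bundle $L$ on it. On the central
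fibre there is an exact sequence
\[
0\to L_B(-T)\to L(\ell o)\to L_A(\ell o)\to0 .
\]
Hence $H^1(L(\ell o))=0$ there, and every section of $L_A(\ell o)$ extends over
$B$. By Grauert's theorem we may trivialize the bundle of the spaces
$H^0(L(\ell o))^2$. We identify its fibres with the central one, whose elements
are pairs $x=(x_A,x_B)$ agreeing at the nodes. One of them is $x_0=(s,\sigma)$.

For small $\rho>0$ take $\lambda_t=\rho^{1/m_t}$. On each neck
\[
z^{-m-1}dz=-\rho^{-1}u^{m-1}du .
\]
So the given isomorphism on $A$, and $\rho^{-1}$ times the given one on $B$,
combine to an isomorphism $L^2\cong K_C(D)$ on the smooth fibre $C$. Here $D$
is the divisor belonging to the set $P$ of remaining ends.

\medskip
{\bf Step 2: the periods.} Each cap has an end, so
$H_2(B\setminus P_B,T)=0$. Since $A$ is connected, the homology sequence of the
pair and excision give
\[
0\to H_1(A\setminus P_A)\to H_1(C\setminus P)\to H_1(B\setminus P_B,T)\to0 .
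\]
We thus obtain a basis of $H_1(C\setminus P)$ from two kinds of curves. The
first are those of the slice of $A$. The second are loops in $B$, and paths in
$B$ between tips, which cross the necks radially and are closed up in $A$.

Let $\Phi_\rho(\tau,x)$ be the map $\Phi$ for this basis, with the periods of
the second kind multiplied by $\rho$. On a neck,
$\rho\,\theta(x)=-\theta(F)u^{m-1}du$, where $F$ is linear in $x$ and
holomorphic on the total space of the family near the node. By dominated
convergence,
\[
\Phi_\rho(\tau,x)\longrightarrow\big(\Phi_A(\tau,x_A),\ \Pi_B(x_B)\big)
\qquad\mbox{as }\rho\to0,
\]
in ${\cal C}^1$ near $(0,x_0)$. The limit vanishes at $(0,x_0)$, and its
differential there is onto. Indeed, we can first prescribe the variation of
$\Phi_A$, and then correct that of $\Pi_B$ by an element of $H^0(L_B(-T))^2$.
So $\Phi_\rho$ has zeros $(\tau_\rho,x_\rho)\to(0,x_0)$ at which its
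differential is onto.

The sections $x_\rho$ have no pole at $o$, and in local frames they are
uniformly close to the nowhere vanishing $x_0$. They are therefore unobstructed
blocks, with the stated genus, degree and ends.

\medskip
{\bf Step 3: convergence.} Normalize the immersions $X_\rho$ at a point of $A$.
They converge smoothly to $X_A$ on compact subsets of $A\setminus P_A$. Fix
$r_0$ so small that, for small $\rho$, (\ref{eq:radial}) applies on each whole
neck $\{|z|\leq r_0,\ |u|\leq r_0\}$ and near each unpaired end of $A$. In
these regions $|X_\rho|\geq c|z|^{-m}-c'$, uniformly in $\rho$.

As in Step 2, $\rho X_\rho$ converges to $X_B$ on compact subsets of
$B\setminus(P_B\cup T)$, where $X_B$ does not vanish. Together with
(\ref{eq:radial}) at the ends of $B$, this gives $|X_\rho|\geq c/\rho$ on all
of $B$ outside the discs $|u|<r_0$. Hence $X_\rho\to X_A$. \epf

\section{Degenerate $k$-noids}

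In this section $(C,P,L,s)$ is a $k$-noid other than the catenoid, so that
$2g-2+k>0$.

\subsection{The Jacobi operator and the period map}

Let $\cL=\Delta+|A|^2$ be the Jacobi operator. Near an end, choose $z$ so that
the rotated Gauss map is $z^r$. The Jacobi equation becomes
\begin{equation}\label{eq:jac}
\Delta_0\phi+\frac{8r^2|z|^{2r-2}}{(1+|z|^{2r})^2}\,\phi=0,
\end{equation}
where $\Delta_0$ is the flat Laplacian. Let ${\cal J}$ and $\cK$ be the spaces
of Jacobi fields which are $O(|z|^{-1})$ and $O(|z|^2)$, respectively, at all
ends. Thus $\dim\cK=\nu$.

By separation of variables, ${\cal J}/\cK$ embeds in the $6k$-dimensional space
of solutions of (\ref{eq:jac}) in the Fourier modes $0,\pm1$. The boundary form
in Green's formula is symplectic on this space and vanishes on ${\cal J}$.
Therefore
\begin{equation}\label{eq:dimJ}
\dim{\cal J}\leq3k+\nu .
\end{equation}

Given a slice and a tangent vector $(\dot\tau,\dot s)$, the derivative of
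$\re\theta$ is a closed form on $C\setminus(P\cup\{o\})$. We call it the
{\it variation form}. Outside $\Omega$ it equals $2\re\theta(s,\dot s)$. Any
local primitive is the derivative of a family of minimal immersions, so its
normal component is a Jacobi field.

\begin{lemma}\label{le:coker}
There is a slice for which the cokernel of $d\Phi$ has dimension at most $\nu$.
In particular a nondegenerate $k$-noid is unobstructed.
\end{lemma}

\pf Take $\ell=g$. Choose Beltrami differentials supported in $\Omega$ which
represent a basis of $H^1(K_C^{-1}(-P))$. This is possible by Serre duality,
because a nonzero meromorphic quadratic differential cannot vanish on a disc.
Their linear combinations define $C_\tau$, with $h=3g-3+k$. The domain of
$\Phi$ has real dimension $2h+4(g+k)$ and its target has dimension
$3(2g+k-1)+4g$. So $d\Phi$ has index $3k-3$.

If $(\dot\tau,\dot s)\in\ker d\Phi$, its variation form has a primitive $Y$ on
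$C\setminus P$, unique up to a constant, and $\langle Y,N\rangle\in{\cal J}$.
Suppose that $\langle Y,N\rangle=0$. Then $Y=dX(V)$ for a vector field $V$
which is $O(|z|)$ at the ends, and the variation of the complex structure is
its Lie derivative along $V$. Hence $V$ is holomorphic near $P$, extends with
zeros on $P$, and trivializes the class of $\dot\tau$ in $H^1(K_C^{-1}(-P))$.
So $\dot\tau=0$ and $V$ is holomorphic. Since $2g-2+k>0$, we get $V=0$, and
then $Y=0$ and $\dot s=0$.

Consequently $\dim\ker d\Phi+3\leq\dim{\cal J}$, and the lemma follows from
(\ref{eq:dimJ}). \epf

\subsection{Adding small ends}

\begin{proposition}\label{pr:add}
Suppose that $\nu>0$ and that some end is catenoidal. Then the $k$-noid is a
limit of unobstructed $n$-noids of the same genus with $n\leq k+2\nu$. All the
additional ends are positive, and positive ends remain positive.
\end{proposition}

\pf Fix $R$ and the slice of Lemma \ref{le:coker}. By (\ref{eq:end}),
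$|\langle X,N\rangle|\to\infty$ at a catenoidal end. Let $U$ be a punctured
coordinate disc about such an end, disjoint from $o$, $\Omega$ and the curves
of the slice, on which $|\langle X,N\rangle|>R+1$. We use the frame $\sqrt{dz}$
on $U$.

\medskip
{\bf Step 1: the effect of a new pole.} For $q\in U$ choose
$\kappa_q(\tau)\in H^0(L_\tau(\ell o+q))$, smooth in $\tau$, with residue $1$
at $q$. Put $\psi_q=-\kappa_q(0)\,js(q)$. The periods of
$2\re\theta(s,\psi_q)$ and the polar part of $\psi_q$ at $o$ form a vector in
the target of $\Phi$. Let $c(q)$ be its class in the cokernel of $d\Phi$.

Suppose that $\sum a_ic(q_i)=0$ with $a_i$ real. Adding a variation form to
$2\sum a_i\re\theta(s,\psi_{q_i})$, we can remove the pole at $o$ and the
periods. The residue of $\theta(s,\psi_q)$ at $q$ is $|s(q)|^2N(q)$, which is
real. So the resulting form has a single-valued primitive $Y$. The function
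$\langle Y,N\rangle$ is a Jacobi field which is $O(|z|^{-1})$ at the ends, and
near $q_i$ it equals $2a_i|s(q_i)|^2\log|z-q_i|+O(1)$. Green's formula gives
\[
\sum a_i|s(q_i)|^2\phi(q_i)=0\qquad\mbox{for all }\phi\in\cK .
\]
Hence $c(q)\mapsto|s(q)|^2\,{\rm ev}_q$ extends to a linear map from the span
of $c(U)$ to $\cK^*$.

A nonzero $\phi\in\cK$ solves (\ref{eq:jac}) across the puncture of $U$ and
vanishes there. By the strong maximum principle and unique continuation, it
takes both signs on $U$. So the convex cone generated by the ${\rm ev}_q$,
$q\in U$, is all of $\cK^*$. By Lemma \ref{le:coker}, the map above is an
isomorphism of the whole cokernel onto $\cK^*$, and $c(U)$ generates the
cokernel as a convex cone.

Choose a basis of the cokernel from $c(U)$. By Carath\'eodory's theorem, the
negative of its sum is a positive combination of at most $\nu$ elements of
$c(U)$. We obtain at most $2\nu$ distinct points $q_i\in U$ such that the
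$c(q_i)$ span the cokernel and satisfy a linear relation with all coefficients
positive.

\medskip
{\bf Step 2: the nonlinear problem.} Consider
\[
\tilde s=s'+\sum\kappa_{q_i}(\tau)v_i,\qquad
s'\in H^0(L_\tau(\ell o))^2,\quad v_i\in\CC^2 .
\]
Let $w_i$ be the constant term of $\tilde s$ at $q_i$. For small real $a_i$,
the real linear system
\[
v_i=-a_i\,jw_i
\]
determines the $v_i$ as smooth functions of $(\tau,s',a)$. It implies
$jv_i=a_iw_i$. So the period around $q_i$ vanishes, and $q_i$ is a positive end
when $a_i>0$.

Define $\tilde\Phi(\tau,s',a)$ from $\tilde s$ in the same way as $\Phi$. It
reduces to $\Phi$ when $a=0$, and $\partial\tilde\Phi/\partial a_i$ represents
$c(q_i)$ at $(0,s,0)$. By Step 1, $d\tilde\Phi$ is onto there, and its kernel
contains a vector with every $\dot a_i>0$. So there is a curve of zeros
$\tilde s_\delta$ with all $a_i>0$ for small $\delta>0$.

Near $q_i$, recentre $z$ and drop the index. Then $\tilde s_\delta=v/z+w+O(z)$
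uniformly in $\delta$, with $w\to s(q)\neq0$. As $v$ and $w$ are Hermitian
orthogonal, $\tilde s_\delta$ has no zero near $q$, and so it is a block.

It is also unobstructed. Its map $\Phi$ consists of the old components together
with the $\im\theta(v_i,w_i)$. By (b), the latter have surjective differential
in $(v_i)$ for small $\delta$. They vanish identically on the family
parametrized by $(\tau,s',a)$, and along that family the old components have
surjective differential.

\medskip
{\bf Step 3: convergence.} On a small disc $|z|\leq r_0$ about $q$ we have, as
$\delta\to0$,
\begin{equation}\label{eq:neck}
X_\delta=X(q)-\re\frac{\theta(v)}z+2a|w|^2N(w)\log|z|+O(r_0)+o(1).
\end{equation}
The second term is orthogonal to $N(w)$ and has length $a^2|w|^2/|z|$. Take
$r_0$ small and then $\delta$ small. For $|z|\geq a^3$ the logarithmic term is
$o(1)$, so $|\langle X_\delta,N(w)\rangle|>R$ by the choice of $U$. For
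$|z|\leq a^3$ the component of $X_\delta$ orthogonal to $N(w)$ has length at
least $|w|^2/a-O(1)$. Thus $|X_\delta|>R$ on these discs.

The same holds near the old ends by (\ref{eq:radial}), and on the remaining
compact set $X_\delta$ converges smoothly to $X$. Letting $R\to\infty$ and
taking a diagonal sequence completes the proof. \epf

\begin{lemma}\label{le:alex}
If the $k$-noid in Proposition \ref{pr:add} has positive ends and is Alexandrov
embedded, then so is $X_\delta$ for small $\delta$.
\end{lemma}

\pf Cut the old ends beyond all the $q_i$, and let $\cW$ be the immersed
handlebody. Away from the $q_i$ its boundary is only slightly perturbed, and
$\cW$ follows the perturbation. Near $q=q_i$, rotate so that $w=(0,c)$ with
$c>0$. Then $v=(ac,0)$ and $N(w)$ points upward. The horizontal projection
$\pi=X_1+iX_2$ satisfies $d\pi=\overline{s_1^2\,dz}-s_2^2\,dz$. Fix $\Lambda$
large and $r_0$ small. There are three overlapping regions.
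\begin{itemize}
\item For $\Lambda a\leq|z|\leq r_0$, $d\pi=-c^2dz$ up to a relative error
$O(\Lambda^{-2}+r_0)$. This part is a graph.
\item For $0<|z|\leq a/\Lambda$, $d\pi=-c^2d(\overline{a^2/z})$ up to a
relative error $O(\Lambda^{-2}+a)$. This part is a graph over an exterior
domain. Since $s_1s_2=ac^2z^{-1}(1+O(a))$, its height decreases along rays as
$z\to0$.
\item On any fixed range of $|z|/a$, the surface, translated and dilated by
$1/a$, converges smoothly to a vertical catenoid whose normal points toward the
axis. The first graph continues its upper half and the second its lower half.
\end{itemize}
Cut the neck by the horizontal plane through its waist, and let $\Delta_q$ be
the planar disc bounded by the cut.

The upper part together with $\Delta_q$ is an embedded disc. It is
${\cal C}^1$ close to the old sheet except for a portion which, by
(\ref{eq:neck}), lies in an arbitrarily small neighbourhood of $X(q)$. In a
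small ball about $X(q)$, replace the half-ball of $\cW$ above the old sheet by
the half-ball above this disc. The lower part, truncated by a distant
horizontal plane, bounds with the two planar discs an embedded ball below
$\Delta_q$, and $N$ points into it. Attaching this ball along $\Delta_q$, for
each $q$, gives the required immersed handlebody. \epf

\section{Nondegeneracy and the existence of the CMC surfaces}

\begin{proposition}\label{pr:nondeg}
An unobstructed $n$-noid is nondegenerate.
\end{proposition}

\pf Suppose that $0\neq\phi\in\cK$, and fix a slice for which $d\Phi$ is onto.
Choose a coordinate disc, away from $P\cup\{o\}$, on which $\phi$ does not
vanish. Let $f\geq0$ be a nonzero smooth function supported in it. Since
$H^1(L(\ell o))=0$, there is a pair $\psi$ of smooth sections of $L(\ell o)$,
holomorphic outside the support of $f$, such that in the frame $\sqrt{dz}$
\[
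\partial_{\bar z}\psi=f\,js .
\]
Then $d(\theta(s,\psi)\,dz)=-f|s|^2N\,d\bar z\wedge dz$ is purely imaginary, so
$2\re\theta(s,\psi)$ is closed. A local primitive $Y$ satisfies
$Y_z=\theta(s,\psi)$. Hence $\langle Y_z,X_z\rangle=0$ and
$\Delta_0Y=-4f|s|^2N$. On a minimal surface $N_{\bar z}$ is a multiple of $X_z$
and $\cL N=0$. The metric is $|s|^4|dz|^2$, and therefore
\[
\cL\langle Y,N\rangle=\langle\Delta Y,N\rangle=-4f|s|^{-2}.
\]

As $d\Phi$ is onto, we can add to $2\re\theta(s,\psi)$ a variation form which
cancels its pole at $o$ and its periods. This does not change the last
equation. We obtain a smooth function $\eta$ on $C\setminus P$ with
$\cL\eta=-4f|s|^{-2}$, and with $\eta=O(|z|^{-1})$, $d\eta=O(|z|^{-2})$ at the
ends. Since $\phi=O(|z|^2)$, Green's formula gives
\[
0=\int\phi\,\cL\eta\,dA=-4\int\phi f|s|^2\,dx\,dy\neq0,
\]
a contradiction. \epf

It now suffices to exhibit $\Sigma_0$ as the limit of a sequence of
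unobstructed $n$-noids $\Sigma^i$ with positive ends, of the stated genus and
with the stated bound on $n$. Indeed, along a subsequence $n$ is constant. By
Proposition \ref{pr:nondeg}, Theorem A applies to each $\Sigma^i$ and gives
nondegenerate CMC surfaces $\Sigma^i_\e$. We then take
$\Sigma_\e=\Sigma_\e^{i(\e)}$, with $i(\e)\to\infty$ sufficiently slowly as
$\e\to0$.

\medskip
\noindent{\bf Proof of Theorem \ref{th:1} (existence):} By (\ref{eq:JM}),
$k\leq d+1-g$, and in particular $g\leq d$. With $E=E_0+P$, the multiplicities
produced by Proposition \ref{pr:raise} have sum
\begin{equation}\label{eq:count}
\sum m_p+2\deg E\leq10d+10g+k-6\leq20d .
\end{equation}

Suppose first that $e=0$. Proposition \ref{pr:raise} exhibits $\Sigma_0$ as a
limit of regular blocks of genus $g$ whose multiplicities are odd and satisfy
(\ref{eq:count}). Attach to each end a cap from Proposition \ref{pr:cap1}. By
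Proposition \ref{pr:glue}, each of these blocks is a limit of unobstructed
$n$-noids of genus $g$ with positive ends and $n\leq40d$. Hence so is
$\Sigma_0$.

Suppose now that $e>0$. Group the ends of even multiplicity into $e$ pairs. In
each pair, enlarge $E$ at one end so that the two new multiplicities become
equal to the larger of them. By (\ref{eq:count}), the $e$ common values have
sum at most $20d$. All the multiplicities together have sum at most $40d$, so
$\deg E\leq20d$. Apply Proposition \ref{pr:raise}, choosing the normals in each
pair to make an angle in $(0,2\pi/3)$. Then join each pair by a cap from
Proposition \ref{pr:cap2}.

By Proposition \ref{pr:glue}, $\Sigma_0$ is a limit of blocks of genus $g+e$
and degree at most $21d+200d$, all of whose ends have odd multiplicity. The
first case applies to these and gives $n\leq40\cdot221\,d<10^4d$. \epf

\noindent{\bf Proof of Theorem \ref{th:2}:} The catenoid is a limit of dilated
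Delaunay surfaces, so assume $2g-2+k>0$. By Lemma \ref{le:coker} if $\nu=0$,
and by Proposition \ref{pr:add} otherwise, $\Sigma_0$ is a limit of
unobstructed blocks of genus $g$ with at most $k+2\nu$ ends. These ends all
have multiplicity one, and at most $k'$ of them are not positive. To each of
those attach the cap of Proposition \ref{pr:cap1} with $m=1$, which replaces it
by two positive ends. This gives $n\leq k+k'+2\nu$. When $k'=0$ no cap is
needed, and the last assertion follows from Lemma \ref{le:alex} and Theorem A.
\epf

\noindent{\bf Proof of Corollary \ref{co:1}:} Here $k=3$ and $k'=2$. By
Nayatani \cite{Na} and Morabito \cite{Mo}, the space of bounded Jacobi fields
has dimension four. It is generated by the translations and the rotation about
the vertical axis. No nonzero translation field lies in $\cK$, since the Gauss
map is unbranched at a catenoidal end. The rotation field does lie in $\cK$,
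since it vanishes at the ends and is invariant under a rotation of order $g+1$.
So $\nu=1$, and Theorem \ref{th:2} gives $n\leq7$. \epf

\noindent{\bf Proof of Corollary \ref{co:2}:} Enlarge the piece to a connected,
smoothly bounded compact domain $K$. Embed a neighbourhood of $K$ conformally
in a compact Riemann surface, and remove a point from each component of the
complement of $K$. By L\'opez's theorem (\cite{Lo}; see
\cite[Theorem 1.2]{AL}), the immersion is a uniform limit on $K$ of complete
conformal minimal immersions of finite total curvature of this punctured
surface. The convergence is smooth in the interior of $K$. A plane is a limit
of catenoids, and Theorem \ref{th:1} applies to every other approximating
surface. \epf

\section{The optimality of the genus}

It remains to prove the last assertion of Theorem \ref{th:1}. The obstruction
is that the spin structure induced by the immersion (see \cite{KS}) does not
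extend across an end of even multiplicity. We give a direct argument.

Let $K$ be obtained from $\Sigma_0$ by removing a very small coordinate disc
about each end. The boundary curve $\gamma_p$ has total geodesic curvature as
close as we wish to $2\pi m_p$, and its Gauss image is as short as we wish.
Suppose that a dilate of some $\Sigma\in\cM_{g',n'}$ contains a domain
sufficiently ${\cal C}^2$ close to $K$. This domain, which we also call $K$,
has the same two properties. Truncate the Delaunay ends of $\Sigma$ beyond $K$
and close them with smooth discs. The result is a closed immersed surface of
genus $g'$.

Let $Z$ be a component of the complement of $K$ in this surface, with genus
$h_Z$ and $\beta_Z\geq1$ boundary curves. Its total curvature is the signed
area of its Gauss image. This is close to an integer multiple of $4\pi$,
because the images of the boundary curves are short. The Gauss--Bonnet theorem
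therefore gives
\[
2-2h_Z-\beta_Z\equiv\sum_{\gamma_p\subset\partial Z}m_p\pmod 2 .
\]
So $\partial Z$ contains an even number $2e_Z$ of curves with $m_p$ even, and
consequently $\beta_Z-1\geq e_Z$. Adding Euler characteristics,
\[
g'=g+\sum_Z(h_Z+\beta_Z-1)\geq g+\sum_Ze_Z=g+e .
\]
This completes the proof of Theorem \ref{th:1}. \epf

\end{document}
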